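# Period relations for elliptic curves over totally real fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E$ be a modular elliptic curve over a totally real field $F$, with non-integral $j$-invariant. We prove that $L(E,1)$ is a rational multiple of the period predicted by Birch and Swinnerton-Dyer. More generally, we prove Deligne's conjecture, or equivalently Oda's period relations, for Hilbert newforms of weight two and trivial central character that are square-integrable at some finite place. We restrict theta constants from a Siegel variety to the Hecke translates of a product of three quaternionic Shimura varieties, and then to flat cycles. This reduces the conjecture for a given form to the known case of a form with complex multiplication.

**Contents.** 1. Introduction. 2. Cohomological representations and period lines. 3. Virtual restriction of theta constants. 4. Restriction to flat cycles. 5. Non-vanishing of the restrictions. 6. Proof of the main results. 7. Perspectives.

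## 1. Introduction

For an elliptic curve $E/\mathbb Q$, the number $L(E,1)$ is an integral along a geodesic of a modular curve, and that curve maps onto $E$. This gives a classical result.

**Theorem (Manin, Shimura).** *If $\omega\neq0$ is an invariant differential on $E/\mathbb Q$, then $L(E,1)\in\mathbb Q\cdot\int_{E(\mathbb R)}|\omega|$.*

Over a totally real field the argument breaks down. The $L$-value is a period of a Hilbert modular variety, whereas $E$ is parametrized by a Shimura curve. The Tate conjecture predicts a correspondence between the two sides, but none is known in general (see the introduction of [IP1]). We prove the period relation that such a correspondence would imply.

### The objects

Let $F$ be totally real, of degree $g$ and discriminant $d_F$, with adele ring $\mathbb A$ and set of real embeddings $I$. Throughout, $\pi$ is a cuspidal representation of $\mathrm{PGL}_2(\mathbb A)$ of parallel weight two. Its Hecke field $T$ is totally real, and $\sigma\pi$ is its conjugate by $\sigma\in\mathrm{Aut}(\mathbb C)$. We omit archimedean factors from $L$-functions and put $L(\pi)=L(1/2,\pi)$.

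Suppose that $A/F$ is an abelian variety attached to $\pi$, with an action of $T$ up to isogeny. Choose a generator $\omega$ of $H^0(A,\Omega^1)$ over $F\otimes T$. For $v\in I$, choose generators $\gamma_v^\pm$ over $T$ of the eigenspaces of complex conjugation on $H_1(A_v(\mathbb C),\mathbb Q)$. The conjugates of $\pi$ are indexed by the embeddings $\iota:T\to\mathbb C$. Let $\omega_{v,\iota}$ be the $\iota$-eigencomponent of $\omega$ on $A_v$, and set
$$\Omega^\varepsilon(\pi_\iota)=\prod_{v\in I}\int_{\gamma_v^{\varepsilon_v}}\omega_{v,\iota}\qquad(\varepsilon\in\{\pm\}^I).$$

### The conjecture of Deligne and Oda

For a Hecke character $\chi$ of finite order, let $G(\chi)$ be its Gauss sum, normalized as in [Sh1].

**Conjecture 1.1** ([De], [Od]). *If $\chi$ has signs $\varepsilon$ at infinity, the numbers*
$$R(\pi,\chi)=\frac{\sqrt{d_F}\;L(\pi\otimes\chi)}{G(\chi)\,\Omega^\varepsilon(\pi)}$$
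*satisfy $\sigma R(\pi,\chi)=R(\sigma\pi,\sigma\chi)$ for every $\sigma\in\mathrm{Aut}(\mathbb C)$.*

Shimura [Sh1] proved this with $\Omega^\varepsilon(\pi)/\sqrt{d_F}$ replaced by a period of the Hilbert newform. The conjecture thus says that these automorphic periods are products of periods of $A$.

Oda [Od] treated base change forms over real quadratic fields, and Blasius [Bl] proved the CM case. In general, Shimura [Sh2], Harris [Ha] and Yoshida [Yo] obtained factorizations of periods modulo $\overline{\mathbb Q}^\times$. Guitart and Molina [GM] obtained partial rational results from Waldspurger's formula. That formula computes squares of periods, so it does not by itself determine the square roots involved.

### Statement of the main results

If $\pi$ is square-integrable at a finite place, then $A$ exists as a factor of the Jacobian of a Shimura curve [YZZ, Ch. 3].

**Theorem 1.2.** *Conjecture 1.1 holds whenever $\pi$ is square-integrable at some finite place.*

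**Corollary 1.3.** *Let $E/F$ be a modular elliptic curve whose $j$-invariant is not an algebraic integer, and let $\omega\ne0$ be an invariant differential defined over $F$. Then*
$$L(E,1)\in\mathbb Q\cdot\frac1{\sqrt{d_F}}\prod_{v\in I}\int_{E(F_v)}|\omega|.$$

### The method

Our approach resembles that of Bergeron [Be]. He pulls back a small automorphic class along all the Hecke translates of a subvariety at once, and studies this *virtual restriction* by local branching laws and see-saw pairs. He uses it to prove non-vanishing, and we use a similar restriction to transport rational structures.

Restricting theta constants gives a form that is rational in de Rham cohomology, up to a constant (§3). Restricting again to flat cycles shows that its periods are rational multiples of $L(\pi)$, up to a constant (§4). Both relations are linear in the periods, and neither constant depends on $\pi$. One CM form therefore determines them.

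The kernel is the one studied by Ichino and Prasanna [IP1], following Shimizu and Shimura. The computation in §4 is modelled on the diagonal restrictions of Eisenstein series in [GKZ] and [DPV].

## 2. Cohomological representations and period lines

The case $g=1$ is due to Shimura, so assume $g\ge2$. Fix a finite place $\mathfrak q$, and let $\mathcal P$ be the set of $\pi$ that are square-integrable at $\mathfrak q$.

We write $x\doteq y$ for equality up to a non-zero factor that depends **neither on $\pi$ nor on the test vectors**. The factor may depend on $\sigma$ and on the auxiliary groups and tori.

### 2.1. The varieties

For $\Sigma\subsetneq I$, put $e(\Sigma)=g-|\Sigma| \bmod 2$. Let $B_\Sigma$ be the quaternion division algebra ramified at $I\smallsetminus\Sigma$, at $\mathfrak q$ if $e(\Sigma)=1$, and nowhere else. Reduced norms are written $\nu$. We identify $B_\Sigma\otimes\mathbb A_f$ with a fixed algebra depending only on $e(\Sigma)$. Put $G_\Sigma=B_\Sigma^\times/F^\times$ and
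$$X_\Sigma=G_\Sigma(F)\backslash(\mathbb C\smallsetminus\mathbb R)^\Sigma\times G_\Sigma(\mathbb A_f).$$
This is a projective limit of smooth projective varieties of dimension $|\Sigma|$.

By the conjugation theorem for Shimura varieties ([DMOS, V], [Mi, II]), each $\sigma$ gives a unique Hecke-equivariant isomorphism
$$\sigma X_\Sigma\simeq X_{\sigma\Sigma}.\tag{2.1}$$
For $\Sigma=\emptyset$ it is the identity on points. The $X_{\{v\}}$ are the complex fibres of one Shimura curve over $F$.

For $v\in\Sigma$, conjugating the $v$-th coordinate defines an involution of $X_\Sigma$. Let $H^\pm(X_\Sigma)\subset H^{|\Sigma|}(X_\Sigma,\mathbb C)$ be the subspace on which all these involutions act by $\pm1$. Cup product puts $H^+$ and $H^-$ in duality.

### 2.2. The period lines

Let $\pi^e$ be the finite part of the Jacquet–Langlands transfer of $\pi\in\mathcal P$ to an algebra of parity $e$. By Matsushima's formula and multiplicity one, $\pi^{e(\Sigma)}$ occurs exactly once in $H^+(X_\Sigma)$, once in $H^-(X_\Sigma)$, and once among the holomorphic forms of top degree. We realize $\pi^e$ in $H^+$ of one fixed variety of each parity. The action on coefficients then gives $\sigma$-linear maps $\pi^e\to(\sigma\pi)^e$.

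Define the lines
$$\ell_\Sigma(\pi)=\mathrm{Hom}\big(\pi^{e(\Sigma)},H^0(X_\Sigma,\Omega^{|\Sigma|})\big),\qquad b_\Sigma(\pi)=\mathrm{Hom}\big(\pi^{e(\Sigma)},H^+(X_\Sigma)\big),$$
where the homomorphisms are Hecke-equivariant. Projection to $H^+$ is an isomorphism $\mathrm{per}:\ell_\Sigma(\pi)\to b_\Sigma(\pi)$. There are $\sigma$-linear maps
$$\sigma:\ell_\Sigma(\pi)\to\ell_{\sigma\Sigma}(\sigma\pi),\qquad \sigma:b_\Sigma(\pi)\to b_\Sigma(\sigma\pi).$$
The first comes from (2.1) and the second from the coefficients. They agree when $\Sigma=\emptyset$.

Put $\ell(\pi)=\bigotimes_v\ell_{\{v\}}(\pi)$ and $b(\pi)=\bigotimes_vb_{\{v\}}(\pi)$. The condition $L(\pi)\neq0$ is stable under conjugation [Sh1]. When it holds, let $m_\pi=L(\pi)^{-1}\mathrm{per}:\ell(\pi)\to b(\pi)$, and define $\delta(\sigma,\pi)\in\mathbb C^\times$ by
$$\sigma\circ m_\pi=\delta(\sigma,\pi)\,m_{\sigma\pi}\circ\sigma.$$
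Then
$$\delta(\sigma\tau,\pi)=\sigma\big(\delta(\tau,\pi)\big)\,\delta(\sigma,\tau\pi).\tag{2.2}$$

The involution of $X_{\{v\}}$ is complex conjugation on the canonical model. In the bases given by $\omega$ and the $\gamma_v^+$, the map $m_\pi$ is therefore multiplication by $\Omega^+(\pi)/L(\pi)$. So Conjecture 1.1 for $\chi=1$ says that
$$\delta(\sigma,\pi)=\sigma(\sqrt{d_F})/\sqrt{d_F}.\tag{2.3}$$

**Lemma 2.1.** *Equation (2.3) holds if $\pi\in\mathcal P$ has $L(\pi)\neq0$ and is induced from a Hecke character of a CM extension $K_0/F$.*

*Proof.* By Faltings' isogeny theorem, $H^1(A)$ becomes, after extension of coefficients, the restriction of scalars from $K_0$ of the motive of that character. Deligne's period for $\mathrm{Res}_{F/\mathbb Q}H^1(A)(1)$ is $\Omega^+/\sqrt{d_F}$. Thus (2.3) is Deligne's conjecture for a critical Hecke character of a CM field, which is Blasius's theorem [Bl]. See also [Ku]. $\square$

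## 3. Virtual restriction of theta constants

A *triple* is an ordered partition $P=(a,b,c)$ of $I$ into three proper subsets, with $a\neq\emptyset$. The sets $b$ and $c$ may be empty.

At each place, one of $B_a,B_b,B_c$ is split and the other two are isomorphic. Hence $B_a\otimes B_b\otimes B_c=\mathrm{End}(W)$ with $\dim_FW=8$. The product of the three canonical involutions is adjoint to a symplectic form on $W$. The group $\mathcal G=B_a^\times\times B_b^\times\times B_c^\times$ acts with similitude $\nu=\nu_a\nu_b\nu_c$. Put
$$\mathcal G^1=\ker\nu,\qquad G=G_a\times G_b\times G_c,\qquad X_P=X_a\times X_b\times X_c.$$
Let $\psi$ be the standard character of $\mathbb A/F$.

### 3.1. The local representation

At a place $w$, choose a split factor and let $B$ be the common algebra of the other two. Then $W_w=B\otimes F_w^2$.

Let $\mathcal S_w$ be the space of functions $\varphi(x,u)$ on $B\times F_w^\times$ that are Schwartz in $x$ and satisfy $\varphi(zx,z^{-2}u)=\varphi(x,u)$. The group $G(F_w)$ acts by Waldspurger's formulas ([W1], [YZZ, §2.1]):
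$$\begin{aligned}
(h_1,h_2)\varphi(x,u)&=\varphi\big(h_1^{-1}xh_2,\ u\nu(h_1)/\nu(h_2)\big),\\
\left(\begin{smallmatrix}1&y\\0&1\end{smallmatrix}\right)\varphi(x,u)&=\psi(yu\nu(x))\,\varphi(x,u),\\
\left(\begin{smallmatrix}y&0\\0&y'\end{smallmatrix}\right)\varphi(x,u)&=|y/y'|\,\varphi(yx,u/yy'),\\
\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)\varphi(x,u)&=\pm|u|^2\textstyle\int_B\varphi(x',u)\,\psi\big(u\,\mathrm{tr}(x\bar x')\big)\,dx'.
\end{aligned}$$
The sign is $+$ exactly when $B$ is split. The *fibre at $u$*, formed by the functions $\varphi(\cdot,u)$, is the even part of the Weil representation of $W_w$ for the character $\psi(u\,\cdot)$.

Let $\mathcal S_P$ be the restricted tensor product of the $\mathcal S_w$ over the finite places. We make the choices depend only on the parities of $a,b,c$, and take $c$ as the split factor when $e(c)=0$. Put
$$\mathfrak h_P(\pi)=\mathrm{Hom}_{G(\mathbb A_f)}\big(\mathcal S_P,\ \pi^{e(a)}\otimes\pi^{e(b)}\otimes\pi^{e(c)}\big).$$
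Define $t_\sigma\in\hat{\mathbb Z}^\times$ by $\sigma\psi(x)=\psi(t_\sigma x)$ for $x\in\mathbb A_f$.

**Lemma 3.1.**

1. *The operator $(\sigma\varphi)(x,u)=\sigma\big(\varphi(x,t_\sigma^{-1}u)\big)$ on $\mathcal S_P$ commutes with $G(\mathbb A_f)$. On fibres it is the restriction of a $\sigma$-linear intertwiner between the Heisenberg representations at $u$ and at $t_\sigma u$.*
2. *$\dim\mathfrak h_P(\pi)\le1$.*
3. *Suppose $e(c)=0$, and put $\varphi^*(x,u)=\varphi(\bar x,u)$. For $\tau\in\mathfrak h_P(\pi)$, the vector $\tau(\varphi^*)$ is obtained from $\tau(\varphi)$ by exchanging the first two factors.*

*Proof.* Part 1 follows from the formulas, because the self-dual measure on $B$ takes rational values on compact open sets.

The other two parts are local. Composition with a Whittaker functional on the split factor is injective on the space of homomorphisms. The resulting map factors through restriction to the set $u\nu(x)=1$, that is, through the regular representation of $B^\times/F_w^\times$. It is therefore a multiple of
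$$f\mapsto\int f(x)\rho(x)\,dx\in\rho\otimes\rho^\vee\simeq\rho\otimes\rho,$$
where $\rho$ is the local component on $B^\times$. This proves part 2.

The operation $*$ becomes $x\mapsto x^{-1}$. So part 3 says that the invariant bilinear form on $\rho$ is symmetric. That form is non-degenerate on the fixed space of any compact subgroup, and some such space is a line. For $B$ split, take the new vector. For $B$ a division algebra, take the vector fixed by a suitable torus (fact (b) of §5). $\square$

By part 1 there are $\sigma$-linear maps $\mathfrak h_P(\pi)\to\mathfrak h_P(\sigma\pi)$. Note also that $\mathfrak h_{\sigma P}=\mathfrak h_P$.

### 3.2. The global kernel

Since $B_c$ is a division algebra, the following result applies.

**Theorem 3.2** (Ichino–Prasanna [IP1, Introduction and Appendix C]). *The metaplectic cover of $\mathrm{Sp}(W)(\mathbb A)$ has a splitting over $\mathcal G^1(\mathbb A)$ that is compatible with the canonical splitting over rational points. For this splitting, the theta lift of the Jacquet–Langlands transfer of $\pi$ to $B_c^\times$ is the product of its transfers to $B_a^\times$ and $B_b^\times$.*

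This splitting agrees locally with that of §3.1, for every choice of split factor. Indeed, the two differ by a character of the reduced norms. By Shimizu's local correspondence [Shz], the model of §3.1 matches Jacquet–Langlands transfers without a twist. Applying Theorem 3.2 to a representation that is Steinberg at $w$ forces the character to be trivial at $w$. At a real place, $\mathcal G^1$ is generated by its derived group and its centre, and it suffices to compare central characters.

The form on $W$ and the character $\psi$ single out a fibre $u_0\in\mathbb A^\times$, which carries the theta distribution $\theta$. At each real place take the Gaussian $\varphi_v(x,u)=1_{u>0}\,e^{-2\pi u\nu(x)}$. Let $H(F)$ be the image of $\mathcal G^1(F)$ in $G(F)$. For $\varphi\in\mathcal S_P$, put
$$\Theta_P(\varphi)(h)=\sum_{\gamma\in H(F)\backslash G(F)}\theta\Big(\big(\gamma h(\varphi_\infty\otimes\varphi)\big)(\cdot,u_0)\Big).\tag{3.1}$$
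The sum is indexed by $F^\times/F^{\times2}$. It is locally finite, because this group is discrete in $\mathbb A^\times/\mathbb A^{\times2}$.

The Gaussian is a lowest weight vector of weight two for the split factor, and is fixed by the other two factors. So $\Theta_P(\varphi)$ is a holomorphic $g$-form on $X_P$.

**Lemma 3.3.** *The component of $\Theta_P$ of type $\pi$ on $X_c$ is non-zero, and has type $\pi$ on all three factors.*

*Proof.* Unfolding (3.1) against a form on $G_c$ gives an average of the usual similitude theta lifts. When the Schwartz function is concentrated near one fibre, it gives a single such lift. Theorem 3.2 therefore gives the assertion, provided the archimedean vector is allowed to vary.

At a real place, $\pi$ corresponds to the trivial representation of the two compact factors. Their invariants in the Fock model are generated by the Gaussian under the split factor. Hence the Gaussian suffices. $\square$

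This component is a non-zero vector
$$\theta_P(\pi)\in\mathfrak h_P(\pi)\otimes\ell_a(\pi)\otimes\ell_b(\pi)\otimes\ell_c(\pi).$$
If $|a|=|b|$, then $e(c)=0$, and exchanging $a$ and $b$ changes the model by $\varphi\mapsto\varphi^*$. The theta distribution is unique up to a scalar, so Lemma 3.1(3) gives
$$\theta_{(b,a,c)}(\pi)\doteq\theta_{(a,b,c)}(\pi).\tag{3.2}$$

### 3.3. Conjugation of the kernel

**Proposition 3.4.** *For $\pi\in\mathcal P$, we have $\sigma\,\theta_P(\pi)\doteq\theta_{\sigma P}(\sigma\pi)$.*

*Proof.* A point of $(\mathbb C\smallsetminus\mathbb R)^I$ gives a complex structure on $W\otimes_{\mathbb Q}\mathbb R$, acting at each place through the split factor. It therefore defines an abelian variety $Z$ up to isogeny. Multiples of the symplectic form by elements of $F^\times$ with suitable signs give polarizations $\lambda$. Elements of $\mathcal G(\mathbb A_f)$ give identifications $\eta$ of the standard module $W_f$ of §3.1 with the rational adelic Tate module of $Z$.

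Let $\mathcal Y_P$ be the set of these objects $y=(Z,\lambda,\eta)$. It maps onto $X_P(\mathbb C)$. The Weil pairing of $y$ equals $\psi(u(y)\langle\ ,\ \rangle)$ for some $u(y)\in\mathbb A_f^\times$. We use two standard facts.

*(i) Conjugation by $\sigma$ maps $\mathcal Y_P$ onto $\mathcal Y_{\sigma P}$, compatibly with (2.1).*

This is the functoriality of the conjugation theorem for the embedding in the Siegel variety and for the adjoint quotient [Mi, II], followed by Hecke translation. Concretely, the three algebras are Hodge substructures of $\mathrm{End}\,H_1(Z,\mathbb Q)$. By Deligne's theorem on absolute Hodge classes [DMOS, I], $\sigma$ carries them to algebras with the same finite completions, split at infinity exactly at $\sigma a$, $\sigma b$ and $\sigma c$. A totally definite factor acts by endomorphisms of $Z$, and is simply transported by $\sigma$.

*(ii) The line spanned by the theta-constant functional of $y$ is compatible with conjugation.*

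This is Mumford's algebraic theory of theta constants [Mu]. The Heisenberg representation at $u(y)$ is $\varinjlim H^0(Z,n^*\mathcal L)$, for a totally symmetric line bundle $\mathcal L$ representing the polarization on a suitable member of the isogeny class. The functional is evaluation at the origin.

By (3.1), the value of the kernel at $x\in X_P(\mathbb C)$ is
$$\Theta_P(\varphi)(x)=\sum_y t_y\big(\varphi(\cdot,u(y))\big).$$
Here $y$ runs over the objects above $x$, modulo the centre. The $u(y)$ are distinct modulo squares and form a discrete set. The map $t_y$ takes values in the line $\Omega^g_x$ and is a multiple of the functional in (ii). It is non-zero on the fibre, as one sees by taking the characteristic function of a sufficiently small lattice.

By (i), (ii) and Lemma 3.1(1), there is a function $r:\mathcal Y_{\sigma P}\to\mathbb C^\times$ such that
$$\sigma\,t_y\,\sigma^{-1}=r(\sigma y)\,t_{\sigma y}.$$
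It is invariant under $\mathcal G(\mathbb A_f)$.

Fix $\lambda$ and $\eta$, and let the complex structure vary in a connected domain $D$. If $\varphi$ is concentrated near the corresponding value of $u$, only one term of the sum survives. Then $r$ is the quotient of the holomorphic forms $\sigma\Theta_P(\sigma^{-1}\varphi)$ and $\Theta_{\sigma P}(\varphi)$. We may choose $\varphi$ so that the denominator is non-zero at any given point. Hence $r$ is holomorphic on $D$.

Hecke invariance makes $r|_D$ invariant under the rational points of the derived group. These are dense in its real points, so $r|_D$ is constant. The Hecke translates of $D$ cover $\mathcal Y_{\sigma P}$, so $r$ is constant. Thus $\sigma\Theta_P(\varphi)\doteq\Theta_{\sigma P}(\sigma\varphi)$, and we take isotypic components. $\square$

## 4. Restriction to flat cycles

### 4.1. The cycles

Let $K\subset B_\Sigma$ be a quadratic field split at the places of $\Sigma$. Let $\mu$ be a character of $[K]=K^\times\mathbb A^\times\backslash\mathbb A_K^\times$ with values $\pm1$.

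At finite level, $[K]$ defines finitely many compact oriented flats of real dimension $|\Sigma|$ in $X_\Sigma$. Weight them by $\mu$ and by a rational Haar measure on the finite adelic torus. This gives a **rational** linear form $\gamma_{K,\mu}$ on $H^{|\Sigma|}(X_\Sigma,\mathbb C)$. Its sign under the involution at $v$ is $\mu_v(-1,1)$.

Choose the base point on these flats. For a holomorphic or antiholomorphic form $f$ of top degree,
$$\gamma_{K,\mu}(f)\doteq\mathscr P_\mu(f):=\int_{[K]}f(t)\mu(t)\,dt.\tag{4.1}$$
At $v\in\Sigma$, the space of $(K_v^\times,\mu_v)$-equivariant functionals on $\pi_v$ has dimension one. Its generator is a Mellin transform in the Kirillov model, and is non-zero on the vectors of weight $\pm2$.

A *system of tori* is a choice, for every $\Sigma\subsetneq I$, of a quadratic field $K_\Sigma\subset B_\Sigma$ that is split at $\Sigma$, and also split at $\mathfrak q$ if $e(\Sigma)=0$. Put $\gamma_\Sigma=\gamma_{K_\Sigma,1}$. The system *detects* $\pi\in\mathcal P$ if $L(\pi)\ne0$ and every $\gamma_\Sigma$ is non-zero on the $\pi$-component of $H^+(X_\Sigma)$. This property is stable under conjugation of $\pi$.

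**Proposition 4.1.** *Fix a system of tori and a triple $P$. For all $\pi$ detected by the system,*
$$\sigma\left(\frac{\mathrm{per}\,\theta_P(\pi)}{L(\pi)}\right)\doteq\frac{\mathrm{per}\,\theta_P(\sigma\pi)}{L(\sigma\pi)}.$$

The rest of this section proves the proposition.

### 4.2. A see-saw pair

The fields $K_a$ and $K_b$ differ at infinity. Let $M=K_aK_b$, and let $K$ be the third quadratic subfield of $M/F$.

At infinity, $K$ is split exactly at $c$. If $e(c)=1$, exactly one of $K_a,K_b$ is split at $\mathfrak q$, so $K$ is not. Hence $K$ embeds in $B_c$.

Let $\mu$ be the quadratic character of $M/K$. It equals $\eta_a\circ N_{K/F}$, where $\eta_a$ is the character of $K_a/F$. So $\mu$ is trivial on $\mathbb A^\times$, and $\mu_v(-1,1)=-1$ for $v\in c$.

The field $M$ acts on $W$ through the first two factors, and its subfield $K$ acts by self-adjoint operators. Since $B_c\otimes K\simeq M_2(K)$, Morita equivalence gives
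$$W\simeq U\otimes_KK^2.$$
Here $U$ is an $M$-line, equipped with a multiple of the norm form of $M/K$. We obtain the see-saw
$$\begin{array}{ccc}B_a^\times\times B_b^\times&&\mathrm{GL}_2(K)\\|&\times&|\\K_a^\times\times K_b^\times&&B_c^\times.\end{array}$$

Identify $K^2$ with $B_c$. The line $K\cdot1$ defines a Lagrangian $W_0\subset W$ that is stable under the torus $S=K_a^\times\times K_b^\times\times K^\times\subset\mathcal G$. The Weil representation of $\mathrm{GO}(U)\times\mathrm{GL}_2(K)$ has Waldspurger's usual model on functions $\varphi(x,u)$ with $x\in U(\mathbb A)$. In this model, evaluation at $x=0$ is the $W_0$-invariant functional.

**Lemma 4.2.** *This model and that of §3 define the same splitting over*
$$R=\{(t_a,t_b,h)\in K_a^\times\times K_b^\times\times B_c^\times:\ \nu(t_a)\nu(t_b)\nu(h)=1\}.$$

*Proof.* The two splittings differ by a unitary character of $R(\mathbb A)$. It is trivial on $R(F)$, because both preserve the theta distribution. It is also trivial on the norm one group of $B_c$, which locally consists of products of commutators in $R$. So it is given by Hecke characters $\xi_a$ of $K_a$ and $\xi_b$ of $K_b$.

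Let $w$ be a finite place, split in $K_a$, at which all data are unramified. Let $\varphi^0$ be the spherical vector and $\lambda_0$ the $W_0$-invariant functional with $\lambda_0(\varphi^0)=1$. We claim that $\lambda_0\big((t_a,1,h)\varphi^0\big)>0$ in both models.

In the model over $K$, this follows from the Iwasawa decomposition, since $\mu$ is trivial above $w$. In the model of §3.1, take $a$ as the split factor and $K_a$ diagonal. Then $\lambda_0$ is integration over a subspace of $B$, and $(t_a,1,h)$ acts by a linear substitution times a positive scalar. This proves the claim.

Thus $\xi_a$ is trivial at almost all split primes, and so $\xi_a=1$. Likewise $\xi_b=1$. $\square$

We can now compute the restriction of (3.1) to $K_a^\times\times K_b^\times\times B_c^\times$ in the model over $K$, with $u$ restricted to $\mathbb A^\times$. Writing $\phi=\varphi_\infty\otimes\varphi$, we get
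$$\Theta_P(\varphi)(t,h)\doteq\sum_{u\in F^\times/F^{\times2}}\ \sum_{x\in U}\big((t,h)\phi\big)(x,u).$$
For $h\in\mathrm{GL}_2(\mathbb A_K)$ with $\det h\in\mathbb A^\times$, put
$$\Phi_\varphi(h)=\int_{\mathbb A^\times/\mathbb A^{\times2}}(h\phi)(0,u)\,du.$$
An upper triangular matrix with diagonal $(y,y')$ acts on the left by $\mu(y)|y/y'|_K^{1/2}$. Moreover $\mu(y)=\mu(y')$, because $yy'\in\mathbb A^\times$. So $\Phi_\varphi$ extends uniquely to a section of the unitary principal series $1\boxplus\mu$ of $\mathrm{GL}_2(\mathbb A_K)$. Let $\mathcal E(\Phi_\varphi)$ be its Eisenstein series. This is defined by analytic continuation, and is regular on the unitary axis.

**Lemma 4.3.** *On $G_c(\mathbb A)$,*
$$\int_{[K_a]\times[K_b]}\Theta_P(\varphi)(t,h)\,dt\doteq\mathcal E(\Phi_\varphi)(h).$$

*Proof.* The pairs $(t_a,t_b)$ with $Nt_a\,Nt_b=1$, taken modulo the pairs $(z,z^{-1})$, form the torus $\mathrm{SO}(U)$. Integrate over this torus first. By the Siegel–Weil formula for anisotropic binary forms [W1, §I], the theta series at each $u$ becomes a fixed constant times the Eisenstein series of its value at $x=0$.

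The remaining integration translates $u$ by the open subgroup $N\mathbb A_{K_a}^\times\cdot N\mathbb A_{K_b}^\times$. Since $K_a\neq K_b$, class field theory shows that this subgroup and $F^\times$ generate $\mathbb A^\times$. So this integration and the sum over $u$ unfold to a constant multiple of the integral defining $\Phi_\varphi$. $\square$

On $G_c(\mathbb A)$, write $\Phi_\varphi(h)=\Phi_\infty(h_\infty)\Lambda(h_f\varphi)$, where $\Lambda$ is a linear form on $\mathcal S_P$.

**Lemma 4.4.** *We have $\Lambda(\sigma\varphi)\doteq\sigma\Lambda(\varphi)$.*

*Proof.* Each Heisenberg representation has one-dimensional $W_0$-coinvariants. These lines form an $S(\mathbb A_f)$-equivariant line bundle on $\mathbb A_f^\times/\mathbb A_f^{\times2}$, and $\Lambda$ factors through its compactly supported sections.

The action on the base is transitive, because at every place the three norm groups generate $F_w^\times$. Also, $\Lambda$ transforms under $S$ by the character $\mu$ of the third factor. These properties determine $\Lambda$ up to a scalar. By Lemma 3.1(1), and since $\mu=\pm1$, the form $\sigma\Lambda\sigma^{-1}$ has the same properties. $\square$

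### 4.3. Proof of Proposition 4.1

Let $\beta$ belong to the $\pi$-component of $H^-(X_c)$, and let $f$ be its antiholomorphic component. Consider the cohomological pairing
$$J(\varphi,\beta)=\big\langle\Theta_P(\varphi),\ \gamma_a\otimes\gamma_b\otimes\beta\big\rangle.$$
By Lemma 3.3 and the signs involved, $J$ is obtained by evaluating $\mathrm{per}\,\theta_P(\pi)$ on $\varphi,\gamma_a,\gamma_b,\beta$. If $\pi$ is detected, $J$ is not identically zero. By (4.1) and Lemma 4.3,
$$J(\varphi,\beta)\doteq\int_{G_c(F)\backslash G_c(\mathbb A)}\mathcal E(\Phi_\varphi)(h)\,f(h)\,dh.\tag{4.2}$$

For a Schwartz function $\Psi$ on $\mathbb A_K^2=B_c(\mathbb A)$, form the Godement section
$$f_\Psi(h,s)=\frac{|\nu(h)|^{s+1}}{L(s+1,\mu)}\int_{\mathbb A_K^\times}\Psi(th)\,\mu(t)\,|Nt|^{s+1}\,dt,$$
with rational measures at the finite places.

Choose $\Psi=\Psi_\infty\otimes\Psi_\varphi$ so that $f_\Psi(\cdot,0)=\Phi_\varphi$. At almost all finite places we take the standard function, and at the others functions supported on primitive vectors. We take for $\Psi_\infty$ a fixed polynomial times the Gaussian. This is possible because the base point lies on the flats, so that $\Phi_\infty$ is finite under the maximal compact subgroup.

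At $s=0$, the finite local Godement sections commute with $\sigma$, since they are finite sums of geometric series with rational ratios. They are determined by their restrictions to $B_c^\times$, whose orbit in each local projective line is dense. By Lemma 4.4 we may therefore take
$$\Psi_{\sigma\varphi}\doteq\sigma\Psi_\varphi.\tag{4.3}$$

Since $B_c$ is a division algebra, $\mathbb P^1(K)=K^\times\backslash B_c^\times$. For $\mathrm{Re}\,s$ large, the integral of the Eisenstein series of $f_\Psi(\cdot,s)$ against $f$ thus unfolds to
$$\frac1{L(s+1,\mu)}\int_{B_c^\times(\mathbb A)}\Psi(h)\,|\nu(h)|^{s+1}\,\mathscr P_\mu(hf)\,dh.$$
The integral is $\mathscr P_\mu$ applied to the image of $f$ under a Godement–Jacquet operator.

By [GJ], the finite part of that operator is $L(s+1/2,\pi)\,Z(\Psi_\varphi,s)$. Here $Z$ is a Laurent polynomial in finitely many $q_w^{-s}$, with values in the operators of finite rank on $\pi^{e(c)}$. It is compatible with $\sigma$, as one sees coefficient by coefficient in the local integrals.

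The archimedean part has finite rank and is holomorphic at $s=0$. By the uniqueness recalled in §4.1, it multiplies $\mathscr P_\mu(f)$ by a scalar that depends only on $\pi_\infty$. This scalar is the same for all $\pi\in\mathcal P$.

Finally, $\beta$ and $\gamma_{K,\mu}$ have the same signs, so $\gamma_{K,\mu}(\beta)\doteq\mathscr P_\mu(f)$. Setting $s=0$, we find that (4.2) becomes
$$J(\varphi,\beta)=\kappa\,L(\pi)\,\gamma_{K,\mu}\big(Z(\Psi_\varphi,0)\beta\big).$$
The constant $\kappa$ is independent of $\pi$, $\varphi$ and $\beta$. It is non-zero because $J$ is not identically zero.

The form $\gamma_{K,\mu}$ is rational. Together with (4.3), this gives
$$\sigma\big(J(\varphi,\beta)/L(\pi)\big)\doteq J(\sigma\varphi,\sigma\beta)/L(\sigma\pi).$$
The vector $\mathrm{per}\,\theta_P(\pi)$ lies in a line, and $\gamma_a$, $\gamma_b$ and the cup product are rational. Choosing $\varphi$ and $\beta$ with $J(\varphi,\beta)\neq0$ proves the proposition. $\square$

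## 5. Non-vanishing of the restrictions

For a quadratic algebra $K/F$ with character $\eta$, put
$$\epsilon_w(\pi,K)=\epsilon(\pi_w)\,\epsilon(\pi_w\otimes\eta_w)\,\eta_w(-1).$$
This sign is $+1$ if $K_w$ is split or $\pi_w$ is a principal series, and $-1$ if $K_w=\mathbb C$. If $K_w$ is an unramified field, it is $(-1)^n$, where $n$ is the conductor exponent of $\pi_w$. We use four known results.

**(a)** (Waldspurger [W1], Tunnell [Tu], Saito [Sa].) Let $K\subset B$. The period over $[K]$ is non-zero on the transfer of $\pi$ to $B$ if and only if $L(\pi)L(\pi\otimes\eta)\neq0$ and $B$ is ramified exactly where $\epsilon_w(\pi,K)=-1$.

**(b)** ([W2].) Let $D$ be the quaternion division algebra over $F_\mathfrak q$. Every irreducible representation of $D^\times/F_\mathfrak q^\times$ has a fixed line under $K_\mathfrak q^\times$ for some quadratic subfield $K_\mathfrak q$. This occurs exactly when the corresponding sign is $-1$.

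**(c)** (Friedberg–Hoffstein [FH].) Suppose that $\pi\otimes\eta$ has root number $+1$. Then $L(\pi\otimes\eta')\neq0$ for infinitely many quadratic characters $\eta'$ that agree with $\eta$ at a given finite set of places.

**(d)** (Hsieh [Hs, Theorem A], extending Hida.) Let $p$ be an odd prime unramified in $F$. Take a self-dual Hecke character of a CM extension of $F$, with a $p$-ordinary CM type, conductor prime to $p$ and root number $+1$. Its anticyclotomic Katz $p$-adic $L$-function has finite $\mu$-invariant, and in particular is non-zero.

**Proposition 5.1.** *Let $\pi\in\mathcal P$ satisfy $L(\pi)\neq0$. There is a system of tori that detects both $\pi$ and some CM representation $\pi_0\in\mathcal P$.*

*Proof.* By (b), choose a field $K_\mathfrak q$ whose sign for $\pi_\mathfrak q$ is $-1$. For each $\Sigma$, impose the following conditions on $K_\Sigma$:

- it is split at $\Sigma$ and complex at $I\smallsetminus\Sigma$;
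- at $\mathfrak q$ it is split if $e(\Sigma)=0$, and equal to $K_\mathfrak q$ if $e(\Sigma)=1$;
- it is split at the other finite places where $\pi$ ramifies.

The negative signs then occur exactly at the ramified places of $B_\Sigma$. Their number is even, so $\pi\otimes\eta_\Sigma$ has root number $+1$. By (c) and (a), we can choose the $K_\Sigma$ so that they detect $\pi$.

We now construct $\pi_0$. Infinitely many irreducible representations of $D^\times/F_\mathfrak q^\times$ have a vector fixed by $K_\mathfrak q^\times$. Only finitely many irreducible representations of this group are one-dimensional or non-dihedral. So there is a dihedral supercuspidal representation of $\mathrm{PGL}_2(F_\mathfrak q)$ whose sign for $K_\mathfrak q$ is $-1$. Say it is induced from a character $\alpha_\mathfrak q$ of a quadratic field $K_{0,\mathfrak q}$.

Choose a CM extension $K_0/F$ with this completion at $\mathfrak q$. Require it to split at every other finite place that divides $2$ or ramifies in some $K_\Sigma$.

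Consider the Hecke characters $\alpha$ of $K_0$ that restrict to $\eta_{K_0}$ on $\mathbb A^\times$ and equal $z/|z|$ at infinity. They form a torsor under the finite order automorphic characters of the norm one torus. This torus is compact at non-split places, and its rational points meet any compact subgroup in a finite set. By allowing ramification at one split place, we can therefore prescribe $\alpha$ at all non-split places, provided it is unramified at almost all of them. We take $\alpha_\mathfrak q$ at $\mathfrak q$, and tame characters at the other ramified places of $K_0$.

The induced representation $\pi(\alpha)$ belongs to $\mathcal P$. It has even conductor exponent away from $\mathfrak q$. It is a principal series at each $w\neq\mathfrak q$ where some $K_\Sigma$ ramifies. Hence its local signs for every $K_\Sigma$ are those of $\pi$.

We may assume that its root number is $+1$. If it is not, choose a large inert prime. Twist by a character of the norm one torus that has conductor one there and is trivial on the roots of unity of $K_0$, extending it trivially to the maximal compact subgroups at all other places. By the Fröhlich–Queyrut formula, this reverses the root number at that prime and at no other. All the $\pi(\alpha)\otimes\eta_\Sigma$ then have root number $+1$ as well.

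Choose a large prime $p$ that splits completely in the Galois closure of $K_0$. Apply (d) to $\alpha$ and to its finitely many twists by the $\eta_\Sigma\circ N$. The product of these non-zero power series is non-zero. So there is an anticyclotomic character $\xi$ of $p$-power order and conductor for which all the corresponding central values are non-zero.

The character $\xi$ is trivial at the non-split places. Thus $\pi_0=\pi(\alpha\xi)$ satisfies the same local conditions as $\pi(\alpha)$, and it is detected by (a). $\square$

## 6. Proof of the main results

### 6.1. From triples to curves

A *tree* $\mathcal T$ is obtained by splitting $I$ into an ordered pair of non-empty sets, the first at least as large as the second, and repeating until only singletons remain.

To the first splitting $I=a\sqcup b$, attach $\theta_{(a,b,\emptyset)}(\pi)$. To every other splitting $\Sigma=a\sqcup b$, attach
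$$\theta_{(a,b,c)}(\pi)\otimes\theta_{(\Sigma,\emptyset,c)}(\pi)^{-1},\qquad c=I\smallsetminus\Sigma.$$
In the product of these vectors, the lines $\ell_c$ and the lines of the intermediate sets $\Sigma$ cancel. What remains is a non-zero vector
$$\theta_{\mathcal T}(\pi)\in\mathfrak h_{\mathcal T}(\pi)\otimes\ell(\pi).$$
Here $\mathfrak h_{\mathcal T}$ is a product of powers of the lines $\mathfrak h_P$ and $\ell_\emptyset$. It depends only on the cardinalities that occur in $\mathcal T$.

For $\pi$ detected by a fixed system of tori, Propositions 3.4 and 4.1 give
$$\sigma\,\theta_{\mathcal T}(\pi)\doteq\theta_{\sigma\mathcal T}(\sigma\pi),\qquad \sigma\big(m_\pi\theta_{\mathcal T}(\pi)\big)\doteq m_{\sigma\pi}\theta_{\mathcal T}(\sigma\pi).\tag{6.1}$$
In the second relation, all factors $L(\pi)$ cancel except the one from the first splitting.

**Lemma 6.1.** *If a permutation $s$ of $I$ has order a power of two, there is a tree $\mathcal T$ with $\theta_{s\mathcal T}(\pi)\doteq\theta_{\mathcal T}(\pi)$.*

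*Proof.* We construct by induction an unordered tree that is stable under $s$. If $s$ has several orbits, split the set into two non-empty stable subsets. If $s$ is a single cycle, split it into the two orbits of $s^2$. Choose an $s^2$-stable tree on one of them and transport it to the other by $s$.

After ordering, $s\mathcal T$ and $\mathcal T$ differ only by exchanges of parts of equal size. Apply (3.2). $\square$

### 6.2. Proof of Theorem 1.2

First take $\chi=1$. We may assume $L(\pi)\neq0$. Choose a system of tori and a CM representation $\pi_0$ as in Proposition 5.1. Below, $\pi'$ runs over the conjugates of $\pi$ and of $\pi_0$.

Let $\Gamma$ be the finite group of permutations of $I$ induced by $\mathrm{Aut}(\mathbb C)$. Fix a tree $\mathcal T$. For $s\in\Gamma$, put
$$r_s(\pi')=\theta_{\mathcal T}(\pi')/\theta_{s\mathcal T}(\pi')\in\mathbb C^\times.$$
If $\sigma$ induces $s$, the two relations in (6.1) give
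$$\delta(\sigma,\pi')\doteq r_s(\sigma\pi').\tag{6.2}$$
The second relation, applied to $\mathcal T$ and to $s\mathcal T$, gives for every $\tau\in\mathrm{Aut}(\mathbb C)$
$$\tau\big(r_s(\pi')\big)\doteq r_s(\tau\pi').\tag{6.3}$$

By Lemma 2.1 and (6.2), the function $r_s$ is constant on the conjugates of $\pi_0$. Put $d_s(\pi')=r_s(\pi')/r_s(\pi_0)$. The unspecified constants now cancel, and we obtain the exact identities
$$\delta(\sigma,\pi')=\frac{\sigma(\sqrt{d_F})}{\sqrt{d_F}}\,d_s(\sigma\pi'),\qquad \tau\big(d_s(\pi')\big)=d_s(\tau\pi').\tag{6.4}$$

The first identity shows that $d_s$ does not depend on the tree. The second shows that $d_s(\pi')$ lies in the Hecke field of $\pi'$, and so is real. Substituting (6.4) into (2.2) gives
$$d_{st}(\pi')=d_s(\pi')\,d_t(\pi').$$
Thus $s\mapsto d_s(\pi')$ is a homomorphism $\Gamma\to\{\pm1\}$. By Lemma 6.1 it is trivial on every element of order a power of two. It is therefore trivial, which proves (2.3).

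Now fix any sign $\varepsilon$. By (b), we can change the root number of a quadratic twist by changing the character at $\mathfrak q$. So (c) provides $d\in F^\times$ whose quadratic character $\chi_d$ has signs $\varepsilon$ and satisfies $L(\pi\otimes\chi_d)\neq0$.

The representation $\pi\otimes\chi_d$ belongs to $\mathcal P$, and its abelian variety is the quadratic twist of $A$. For suitable generators,
$$\Omega^+(\pi\otimes\chi_d)=\Omega^\varepsilon(\pi)\big/\sqrt{N_{F/\mathbb Q}\,d},\qquad G(\chi_d)\in\mathbb Q^\times\sqrt{N_{F/\mathbb Q}\,d}.$$
The case already proved therefore gives Conjecture 1.1 for $(\pi,\chi_d)$.

Finally, by [Sh1], the quotient of $L(\pi\otimes\chi)/G(\chi)$ by $L(\pi\otimes\chi_d)/G(\chi_d)$ is $\mathrm{Aut}(\mathbb C)$-equivariant for every $\chi$ with signs $\varepsilon$. This gives the general case. $\square$

### 6.3. Proof of Corollary 1.3

At a pole of $j(E)$ the reduction is potentially multiplicative, so the associated representation is special there. By Faltings' theorem, $E$ is isogenous over $F$ to the corresponding factor of the Jacobian of the Shimura curve. Apply Theorem 1.2 with $T=\mathbb Q$ and $\chi=1$. $\square$

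## 7. Perspectives

The finite square-integrable place makes every algebra $B_\Sigma$ available, and our argument does not remove this hypothesis. Without it, and with $g$ even, $\pi$ occurs on no Shimura curve.

We also do not construct the algebraic correspondence that should explain Theorem 1.2. For two quaternion algebras with the same ramification at infinity, the corresponding Hodge classes are constructed in [IP2]. An integral form of Proposition 3.4 would bear on the conjectures of [IP1], and on the denominators of the rational number in Corollary 1.3.
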